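# Gaussian eigensections of quantum propagators on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Berry's random wave conjecture, in the phase space form proposed by Leboeuf–Voros and Hannay, for almost every small smooth Hamiltonian perturbation of a hyperbolic automorphism of the two-torus. The perturbation does not depend on the semiclassical parameter. Every sequence of eigensections of the Berezin–Toeplitz propagator, seen at the Planck scale around a random point, converges to the Gaussian entire function. The proof controls the smoothed spectral projectors almost down to the mean level spacing.

## 1. Introduction

Over a bounded time, the quantum propagator of a Berezin–Toeplitz operator follows the classical flow. Its kernel is a Lagrangian state, whose symbol was computed by Charles and Le Floch [CL]. Its eigensections depend on much longer times, of the order of the dimension of the quantum space.

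When the classical dynamics is chaotic, Berry [Be1] predicted that eigenfunctions look like Gaussian random waves. For holomorphic sections, this prediction was developed in [LV, Ha, NV]: a chaotic eigensection should resemble a Gaussian analytic function, and its zeros should have universal statistics. We prove this for typical perturbed cat maps.

### 1.1 The quantum propagator

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$, with coordinates $x=(p,q)$ and its standard complex structure. Let $\mathcal H_k$ be the space of holomorphic sections of the $k$-th power of the prequantum bundle of $4\pi\,dp\wedge dq$. Its dimension is $N=2k$. Norms are computed with the Lebesgue measure of mass one.

The Toeplitz operator of $e_\xi(x)=e^{2\pi i\xi\wedge x}$ is $T_k(e_\xi)=e^{-\pi|\xi|^2/2N}O_\xi$, where $O_\xi$ is the unitary Weyl operator. Fix a hyperbolic matrix $\Lambda\in SL_2(\mathbb Z)$. Its quantization $\hat\Lambda$ is unitary and satisfies $\hat\Lambda O_\xi\hat\Lambda^{-1}=O_{\Lambda\xi}$.

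Let $\mathcal X$ be the space of pairs $(H,V)$ of smooth real periodic functions $H(t,x)$ and $V(q)$. Let $U_{k,t}$ solve $(ik)^{-1}\partial_tU_{k,t}+T_k(H_t)U_{k,t}=0$ with $U_{k,0}=1$. We study
$$U=\hat\Lambda\,U_{k,1}\,e^{-ikT_k(V)}.$$
For small $(H,V)$, this operator quantizes an Anosov map, which is in general nonlinear.

### 1.2 The result

Let $u\in\mathcal H_k$ and $x\in\mathbb T$. Choose a unit vector in the fibre at $x$, and trivialize the bundle by parallel transport along the segments issued from $x$. Then
$$u^x(a):=u\big(x+a/\sqrt{\pi N}\big)=e^{-|a|^2/2}F_{u,x}(a),\qquad a\in\mathbb C,$$
with $F_{u,x}$ entire. The *Gaussian entire function* is $F_\infty(a)=\sum_nz_na^n/\sqrt{n!}$, where the $z_n$ are independent standard complex Gaussians.

**Theorem 1.1.** *There are a neighbourhood $\mathcal U$ of $0$ in $\mathcal X$ and a Gaussian measure on $\mathcal X$, of full support, with the following property. For every translate of this measure, almost every $(H,V)\in\mathcal U$ satisfies:*

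*If $u_k\in\mathcal H_k$ is any sequence of normalized eigensections of $U$, and $x$ is a random point of $\mathbb T$ with any fixed density, then $F_{u_k,x}$ converges in law to $F_\infty$, for the topology of locally uniform convergence.*

No subsequence and no eigensection is discarded. Since all translates are allowed, the property is prevalent in $\mathcal U$ in the sense of [HSY].

**Corollary 1.2.** *For these $(H,V)$ and $(u_k)$, the rescaled zeros of $u_k$ around $x$ converge in law to the zeros of $F_\infty$. The Husimi density $|u_k(x)|^2$ converges in law to an exponential variable of mean one, and $|u_k|^2dx\to dx$ weakly.*

The first assertion follows from Hurwitz's theorem. The last follows from the second, by Fatou's lemma applied to an open set and to its complement.

Some exceptional set is necessary: the corollary fails for $H=V=0$ by [FND]. Our proof does not exhibit an explicit pair $(H,V)$.

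### 1.3 Discussion

A smooth random Hamiltonian offers only $k^\delta$ usable random parameters, with $\delta$ arbitrarily small, whereas $U$ has $N^2$ entries. In exchange, the law of $U$ is almost invariant under large changes of these parameters. We show that, on a narrow spectral window, these few directions act like a full Gaussian matrix.

For windows of width a small negative power of $k$, this follows from a count of orbits that shadow each other. The property then reproduces itself on narrower and narrower windows. When the window is narrow enough, the perturbation can be coupled with a matrix from the Gaussian unitary ensemble (GUE).

### 1.4 Comparison with earlier results

For ergodic maps, the zeros of most eigensections equidistribute at the macroscopic scale [NV, SZ]. The formulation of Berry's conjecture through local limits comes from [ABL, In].

In negative curvature, Gaussian local limits are known for propagated Lagrangian states, with a generic phase [IR] or with a noise depending on Planck's constant [IV1]. Such noise also gives improved sup-norm bounds [IV2] and smoothed spectral statistics at logarithmic scales [Mo]. Gaussian eigenvectors are known for Wigner matrices [BY]. We know of no published Gaussian limit in phase space for all eigensections of a fixed smooth Anosov map.

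Several ideas are borrowed. The weights of Section 6 and the proof of Lemma 6.1 follow [FRS, FT]. The orbit count is related to the diagonal approximation [Be2] and to the encounters of [SR]. Section 4 uses characteristics as in [SW] and chains of resolvents as in [CES], and is close in spirit to [BBH]. Lemmas 3.3 and 4.2 adapt the principle that long random products form designs [HL].

### 1.5 Outline of the paper

Section 2 introduces the random perturbations. Section 3 treats small polynomial times, up to two statements whose proofs are postponed to Section 6. Section 4 passes to narrow spectral windows. Section 5 concludes.

## 2. Random kicks

### 2.1 Reduction to an estimate at level $k$

Let $\mathcal U$ be a ball of small radius $\epsilon_*$ for a $C^{s_*}$ norm. The constants $s_*,\epsilon_*$ depend only on $\Lambda$ and are fixed in Section 6.

Fix a small $\delta>0$. Assume that the real Fourier coefficients of $(H,V)$ are independent Gaussians, with arbitrary means, and with standard deviation at least $k^{-1/2}$ at frequencies at most $k^\delta$.

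An event holds *with overwhelming probability* (w.o.p.) if its complement, intersected with any smaller concentric ball, has probability $O(k^{-\infty})$. We write $X\prec a$ if, for every $\epsilon>0$, $\|X\|\le k^\epsilon a$ w.o.p. All constants are uniform in the law of $(H,V)$.

The quantities we estimate have polynomial a priori bounds and Lipschitz constants. We may therefore take expectations in $\prec$, and use nets to make estimates simultaneous in their parameters.

Fix $a_1,\dots,a_n\in\mathbb C$ and a bounded Lipschitz function $f$. Set
$$\mathcal F(u)=\int_{\mathbb T}f\big(x,u^x(a_1),\dots,u^x(a_n)\big)\,dx .$$
Let $\mathcal F_\infty$ be the expectation of this integral when $u^x(a)$ is replaced by $e^{-|a|^2/2}F_\infty(a)$.

**Theorem 2.1.** *There is $c_0(\delta)>0$ such that, w.o.p., every normalized eigenvector of $U$ satisfies $|\mathcal F(u)-\mathcal F_\infty|\le k^{-c_0}$.*

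*Proof of Theorem 1.1.* Halve $\mathcal U$, and enumerate a countable convergence-determining family of statistics $\mathcal F$, with the $a_i$ in $\mathbb Q[i]$. Apply Theorem 2.1 with $\delta=1/n$. For $k\ge k_n$, the first $n$ statistics are within $1/n$ of their limits, outside an event of probability $k^{-2}$.

Take $k_n$ increasing, and put $n(k)=\max\{n:k_n\le k\}$. Give the frequency $\xi$ the standard deviation
$$e^{-|\xi|}+\sup\{k^{-1/2}:k^{1/n(k)}\ge|\xi|\}.$$
This decays faster than any power of $|\xi|$, so it defines a measure on $\mathcal X$. The Borel–Cantelli lemma gives convergence of the finite-dimensional distributions. Tightness follows from $\int|F_{u,x}(a)|^2dx=e^{|a|^2}$. ∎

### 2.2 The kicks

We use three scales:
$$M=\lceil k^{\delta/10}\rceil,\qquad r=k^{-\delta_0},\qquad T=k^{\delta_1}.$$
Here $\delta_0$ is a small multiple of $\delta$. The exponent $\delta_1$ is chosen small after all the other constants of Section 3. We write $\|X\|_\ell$ for Schatten norms, $\operatorname{hs}(X)=\|X\|_2/\sqrt{\dim}$, and $\langle X\rangle=N^{-1}\operatorname{Tr}X$.

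Let $K=(F_M-1)/(M-1)$, where $F_M$ is the Fejér kernel. Thus $K(0)=1$ and $K\ge-1/(M-1)$. Write $K(q-q')=\sum_aA_a(q)A_a(q')$, where the $A_a$ are $2M-2$ multiples of sines and cosines.

We also denote by $A_a$ the corresponding Weyl operators. They are diagonal in the position basis, traceless and orthogonal, with $\sum A_a^2=1$ and $\operatorname{hs}(A_a)^2\lesssim1/M$. Set
$$A_h=\sum h_aA_a,\qquad U_h=Ue^{iA_h},\qquad S[X]=\sum A_aXA_a .$$
For a function $F$ of $U$, the derivatives $\partial_aF$ and the Laplacian $\Delta F$ refer to $h\mapsto F(U_h)$. We write $\partial^jF$ for the derivative in $j$ independent standard Gaussian directions, called *letters*.

For $|h|\le M^2$, the change $U\mapsto U_h$ is a shift of $V$ of Cameron–Martin norm at most one. Such a shift turns a probability $\mathsf p$ into $O(\sqrt{\mathsf p})$. Hence *a statement holds w.o.p. for $U$ if and only if it holds w.o.p. for $U_h$*. We call this *quasi-invariance*. It also applies to shifts of $H$ by $k^{-1}$ times a trigonometric polynomial of degree and size at most $k^\delta$.

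We use four standard facts. Here $h,h'$ are independent standard Gaussian vectors.

- **(T1)** $\sum h_aC_a\prec\|\sum C_aC_a^*\|^{1/2}+\|\sum C_a^*C_a\|^{1/2}$ for matrices of polynomial size [Tr].
- **(T2)** A Gaussian polynomial of bounded degree, with values in a normed space, has equivalent moments. So it is $\prec$ its $L^1$ norm [LT].
- **(T3)** $\|F(h)-\mathbb EF\|_{L^q}\le\frac\pi2\|\partial_{h'}F(h)\|_{L^q}$ in any normed space [Pi].
- **(T4)** Let $F$ be holomorphic and bounded by $k^C$ on the disc of radius $|I|$ centred at the midpoint of a segment $I$. Then $|I|\sup_I\|F'\|\lesssim(\log k)^2\sup_I\|F\|+k^{-D}$ for every $D$. This is Markov's inequality for a Taylor polynomial of degree $O(\log k)$.

**Lemma 2.2.** *Let $F$ be a matrix function of $U$. Let $a$ and $\sigma<1$ be powers of $k$. If $F\prec a$ and $\sigma^j\partial^jF\prec a$, then $\sigma\partial F\prec a$.*

*Proof.* For $G=\partial^{i-1}F$ and $\sigma'\le1$, Gaussian integration by parts gives
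$$\partial_{h'}G(U)=\frac1{\sigma'}\sum_ah'_aC_a-\int_0^{\sigma'}\mathbb E_h\,\partial_h\partial_{h'}G(U_{xh})\,dx,\qquad C_a=\mathbb E_h\big[h_aG(U_{\sigma'h})\big].$$
Bessel's inequality bounds $\sum C_aC_a^*$ and $\sum C_a^*C_a$ by $\mathbb E_h\|G(U_{\sigma'h})\|^2$.

Let $\alpha_i\ge0$ be the least exponent with $\sigma^i\partial^iF\prec ak^{\alpha_i}$. Take $\sigma'=\sigma k^\epsilon$. By (T1) and quasi-invariance, $\alpha_i\le\max(\alpha_{i-1}-\epsilon,\alpha_{i+1}+\epsilon)$. Now $\alpha_0=\alpha_j=0$. If $\max_{i\le j}\alpha_i$ were positive, the last index attaining it would contradict this inequality for small $\epsilon$. ∎

### 2.3 Resolvents

For $\omega>0$ and $0<\eta<1$, put
$$G(\omega)=\sum_{t\ge1}e^{-\omega t}U^t,\qquad\rho(\omega)=1+G+G^*,\qquad R_\eta=\eta^{1/2}|1-e^{-\eta}U|^{-1/2}.$$
The positive operator $\rho(\omega)$ is a smoothed spectral projector at the eigenvalue $1$. Other eigenvalues are reached by replacing $U$ with $e^{iE}U$, and our estimates will hold for all $E$. The spectral theorem gives
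$$1+|G(\omega)|\lesssim\max(\eta^{-1},\omega^{-1})R_\eta^2,\qquad\eta^{-1}R_\eta^2\lesssim\sum_{\omega\in[\eta,2]\text{ dyadic}}\rho(\omega).\tag{2.1}$$
Differentiating $G=(e^\omega U^{-1}-1)^{-1}$, we find
$$\partial_aG=iGA_a(1+G),\qquad(\Delta-\partial_\omega)G=-GZ(1+G),\qquad Z=S[1+2G]-1.\tag{2.2}$$

**Lemma 2.3.** *Assume $R_\eta S[\rho(\omega)]R_\eta\prec1$ for $\omega\ge\eta$. Let $h$ be standard Gaussian, and let $x\in\mathbb C$ with $|x|\le k^{-\epsilon}\sqrt\eta$. Then $\eta R_\eta^{-1}G(U_{xh},\omega)R_\eta^{-1}\prec1$ for $\omega\ge\eta$. For real $x$, we have $R_\eta(U_{xh})R_\eta^{-1}\prec1$.*

*Proof.* By (T1) and (2.1), $R_\eta A_hR_\eta\prec\sqrt\eta$. So $Y=e^{ixA_h}-1$ satisfies $R_\eta YR_\eta\prec k^{-\epsilon}\eta$. Expand $1+G(U_{xh})=(1-GY)^{-1}(1+G)$ in a Neumann series, and apply (2.1). ∎

## 3. Propagation for small polynomial times

### 3.1 Networks

The operator $\mathbf K=\sum A_a\otimes A_a$ acts on $\mathcal H_k\otimes\mathcal H_k$ (*case $+$*) or on $\mathcal H_k\otimes\overline{\mathcal H}_k$ (*case $-$*). In case $-$, operators in the second factor are understood to be conjugated. The space is then that of matrices, $\mathbf K=S$, and $U\otimes\bar U=\operatorname{Ad}U$. Let $\Omega$ be the projector $X\mapsto\langle X\rangle1$.

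Let $\chi$ be the Fejér kernel on $\mathbb T$ of order $\lceil r^{-1/4}\rceil$, normalized by $\chi(0)=1$. The operator $\boldsymbol\chi=\sum\hat\chi(\xi)O_\xi\otimes\bar O_\xi$ multiplies $O_\zeta$ by $\chi(\zeta/N)$. It tests whether two trajectories are close.

**Lemma 3.1.** *There is $l\asymp\log k$ such that, for every $D$ and some fixed $l'$, the operator $\mathcal E=(\boldsymbol\chi\operatorname{Ad}U^l)^{l'}\boldsymbol\chi$ equals $\Omega+O(k^{-D})$.*

We introduce some vocabulary.

- A *strand* is $U^t$ (sign $+$) or $\bar U^t$ (sign $-$), with $t\le2T^2$. It has *positions* $0,\dots,t$.
- A *vertex* is a combination of products $O_{\xi_1}\otimes\dots\otimes O_{\xi_m}$, with $|\xi_i|\le2M$ and coefficients bounded in $\ell^1$. Its factors are inserted at given positions. Its *symbol* is the corresponding trigonometric polynomial.
- A *network* is a tensor product of strands with boundedly many vertices inserted.
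- A *line* $(i,i')$ is the vertex $\mathbf K$ at two positions $i\ne i'$. Its symbol is $K(q_i-q_{i'})$.

An *obstruction* is one of the following.

**(a)** A line joining two strands of the same sign.

**(b)** Two lines $(i,i')$ and $(j,j')$, with $i<j$ on one strand, such that $j'$ is not the position $i'+j-i$ on the strand of $i'$.

**(c)** An *exit* $(\operatorname{Ad}U^{ll'}-\mathcal E)\mathbf K$ on two strands of opposite signs. This is a vertex with symbol $K(q_i-q_{i'})\big(1-\prod_{m=0}^{l'}\chi(x_{i+ml}-x_{i'+ml})\big)$.

Put $\tau=\log^2k$. Obstructions are *separated* if positions belonging to different ones are at least $\tau$ apart, and the intervals $[i,j]$ in (b) are disjoint.

**Theorem 3.2.**

1. *For $1\le t\le2T^2$, we have $\operatorname{hs}(S[U^t])\prec M^{-1/4}$.*
2. *Let $\mathcal N$ be a network with $d$ strands, each of length at least $\tau$, and $n$ separated obstructions. Then $\operatorname{hs}(\mathcal N)\prec r^{cn-Cd}$, where $c,C>0$ depend only on $\Lambda$.*

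Lemma 3.1 and Theorem 3.2 are proved in Section 6.

### 3.2 One propagator

Let $\Xi$ be a matrix with independent complex Gaussian entries of variance $1/N$. Thus $\mathbb E\,\Xi\otimes\bar\Xi=\Omega$.

**Lemma 3.3.** *For every $p$ there is $j_0$ with the following property. Let $\mathcal W$ be obtained by inserting boundedly many independent letters $A_{h_i}$ into $U^t$, with $t\le T^2$. Assume that at least $j_0$ letters are followed by a gap of length at least $2\tau$. Let $\mathcal L$ be a linear map into matrices of size at most $N^2$, independent of these letters. Then*
$$\mathcal L(\mathcal W)\prec N^{1/p}\,\mathbb E_\Xi\|\mathcal L(\Xi)\|+k^{-1}\|\mathcal L\|.$$

*Proof.* Write each real Gaussian vector as $(z+\bar z)/\sqrt2$. We may then assume that the letters are complex Gaussian. By (T2), it suffices to estimate $\mathbb E\operatorname{Tr}(\mathcal L(\mathcal W)\mathcal L(\mathcal W)^*)^p$.

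This is a linear functional of $\mathbb E\,\mathcal W^{\otimes p}\otimes\bar{\mathcal W}^{\otimes p}$, of norm at most $N^{Cp}\|\mathcal L\|^{2p}$. By Wick's formula, this tensor is a sum of networks. In each one, every letter contributes $p$ lines, which pair the positive strands with the negative strands.

Choose $n$ so large that networks with $n$ separated obstructions are negligible, by Theorem 3.2. Consider the letters followed by long gaps. Each change of pairing between consecutive ones gives an obstruction (b). So, for $j_0$ large, we may assume that $n$ consecutive ones have the same pairing.

At each of their lines, split $\operatorname{Ad}U^{ll'}\,\mathbf K$ into $\mathcal E\mathbf K$ and an exit. The terms in which all $n$ letters have an exit are negligible. In any other term, some letter carries $(\mathcal E\mathbf K)^{\otimes p}$. By Lemma 3.1, we replace this by $\Omega^{\otimes p}$.

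Represent $\Omega^{\otimes p}$ with $p$ independent copies of $\Xi$, and expand the other vertices. We obtain a bounded combination of expected traces of products of $2p$ factors, each of the form $\mathcal L(X\Xi Y)$ or its adjoint, with $X,Y$ unitary. Since $X\Xi Y$ has the law of $\Xi$, Hölder's inequality concludes. ∎

Set $\mathbf K^\circ=\mathbf K-\Omega$ in case $-$, and $\mathbf K^\circ=\mathbf K-N^{-1}\mathrm{flip}$ in case $+$. Let $\mathbf X=(\mathbf K+(M-1)^{-1})^{1/2}$, multiplied by $1-\Omega$ in case $-$. Then $\mathbf X^2=\mathbf K^\circ+O(1/M)$. Fix a small $\alpha>0$.

**Proposition 3.4.** *For $\omega\ge T^{-1}$ and $T^{-1}\le\eta\le T^{-1/2}$,*
$$\mathbf X(G(\omega)\otimes1)\mathbf X\prec T^\alpha,\qquad R_\eta S[G(\omega)]R_\eta\prec T^{5\alpha}\sqrt\eta .$$
*Moreover, $S[U^t]\prec T^{-10}$ for $T^\alpha\le t\le T^2$.*

*Proof.* We claim that $F=\mathcal L(U^t)\prec T^{-10}$ for $T^{\alpha'}\le t\le T^2$, in three cases:

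- $\mathcal L=S$ and $\alpha'=\alpha$;
- $\mathcal L(Y)=\mathbf X(Y\otimes1)\mathbf X$ and $\alpha'=\alpha$;
- $\mathcal L(Y)=S[U^{t'}]\,Y\,S[U^{t'}]^*$ with $1\le t'\le T^\alpha$, and $\alpha'=8\alpha$.

The proposition follows by summing over $t$. In particular, the third case and (2.1) give $\|S[U^{t'}]R_\eta\|^2\prec\eta T^{8\alpha}$.

*High derivatives are small.* In all cases $\partial^i\mathcal L\prec T^{i\alpha'/8}$ and $\mathbb E_\Xi\|(\partial^i\mathcal L)(\Xi)\|\prec T^{C_i}M^{-1/4}$. This follows from (T1). In the third case we also use Theorem 3.2(1), and (T4) on segments of length $T^{-3}$.

The derivative $\partial^iU^t$ is a sum of $t^i$ words. Lemma 3.3, with $N^{1/p}\le M^{1/10}$, applies to all but $O(t^{j_0}\tau^i)$ of them. Hence $\partial^jF\prec T^{2j_0+j\alpha'/8}$. With $\sigma=T^{-\alpha'/4}$ and $j$ large, we get $\sigma^j\partial^jF\prec T^{-10}$.

*Low frequencies are absent.* The frequencies of $h\mapsto U_h^t$ are the vectors $\sum_{i\le t}A(q_i)$. Their squared lengths are $\sum_{i,i'}K(q_i-q_{i'})\ge t-t^2/(M-1)$. So all frequencies of $h\mapsto F(U_h)$ have length at least $\sqrt t/2$.

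Let $F_\gamma=e^{\gamma\Delta/2}F$. Choose a real function $b(h)$ with $\|b\|_{L^2}=1$, with Fourier support in the unit ball, and with half the mass of $b^2$ in $|h|\le M^2$. Put $I_m=\int|\nabla^mb|^2\|F_\gamma(U_h)\|_2^2\,dh$. We have
$$\partial_\gamma I_0=-\int\|\nabla(bF_\gamma)\|_2^2+I_1 ,$$
and likewise for the derivatives of $b$. Plancherel's formula gives $\partial_\gamma I_m\le-\frac t9I_m+I_{m+1}$. Since $\sup_mI_m\le k^C$, we obtain $I_0\le k^Ce^{-\gamma t/10}$. By quasi-invariance, $F_\gamma(U)=O(k^{-\infty})$ w.o.p. for $\gamma=T^{-3\alpha'/4}$.

*Conclusion.* Suppose $F\prec a$ with $a\ge T^{-10}$. Lemma 2.2 gives $\partial F\prec a/\sigma$. Therefore $F-F_\gamma\prec a\sqrt\gamma/\sigma=aT^{-\alpha'/8}$. We iterate this improvement. ∎

### 3.3 Two propagators

**Proposition 3.5.** *For $\eta=T^{-1}$ and $\mathbf R=R_\eta\otimes R_\eta$, we have $\eta^{-1}\mathbf R\mathbf K^\circ\mathbf R\prec T^{-1/5}$ in both cases.*

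*Proof.* For $T^{-1}\le\eta\le T^{-1/2}$, let
$$\Psi(\eta)=\eta\,\mathbf X(G\otimes G')\mathbf X,\qquad G=G(\eta),\quad G'\in\{G,G^*\}.$$
By (2.1) and Proposition 3.4, $\mathbf X(|G|\otimes1)\mathbf X\prec T^\alpha$, and likewise in the second factor. So $\Psi\prec T^\alpha$.

*$\Psi$ is almost nilpotent.* Removing the times below $2\tau$ or above $T^2$ from $G$ and $G'$ changes $\Psi$ by $O_\prec(\eta T^\alpha)$. The $n$-th power of the rest is a sum of chains, in which factors $\mathbf U=U^t\otimes U^{\pm t'}$ alternate with $\mathbf X^2$.

In case $+$, replace $\mathbf X^2$ by $\mathbf K$. In case $-$, replace it by $(1-\Omega)\mathbf K(1-\Omega)$. If $\mathbf U\ne\operatorname{Ad}U^t$, Theorem 3.2(1) lets us remove the two factors $1-\Omega$ next to $\mathbf U$, with an error $M^{-1/4}$. If $\mathbf U=\operatorname{Ad}U^t$, then $(\mathbf U-\Omega)\mathbf K$ is an exit followed by free propagation, up to $O(k^{-D})$.

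Transpose the second strand if it runs backward, which preserves the Hilbert–Schmidt norm. Each interior factor $\mathbf U$ now gives an obstruction, and taking every third one gives separated obstructions. For $n=n(\delta_0)$ large, every chain is $\prec M^{-1/4}$. Hence
$$\Psi^n\prec\eta T^{n\alpha}.\tag{3.1}$$

*$\Psi$ varies slowly.* Lemma 3.3, applied in either factor, gives $\partial^j\Psi\prec T^{4j_0+4}$. By Lemma 2.2 with $\sigma=T^{-\alpha}$, we have $\partial\Psi\prec T^{2\alpha}$. Thus $\Psi(U_{xh})-\Psi(U)\prec|x|T^{2\alpha}$ for real $x$. By Lemma 2.3, we can apply (T4) at the scale $k^{-\epsilon}\sqrt\eta$. Averaging the second derivative over $h$ gives $\eta\Delta\Psi\prec\sqrt\eta\,T^{2\alpha}$.

*A Riccati equation.* Compute $\Delta\Psi$ by (2.2), and write $\mathbf K=\mathbf X^2+O(1/M)$, plus $\Omega$ in case $-$. We get
$$\eta\Delta\Psi=\eta\partial_\eta\Psi-\Psi\pm2\Psi^2+O_\prec(T^{6\alpha-1/4}).$$
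Indeed, the terms containing $Z$ are $\prec T^\alpha\|R_\eta ZR_\eta\|$. Those in which a factor $1+G$ is replaced by $1$ are $\prec\eta T^{2\alpha}$. The term containing $\Omega$ is $\prec T^CM^{-1/2}$, by Theorem 3.2(1).

It follows that, for $m\le n$,
$$\eta\partial_\eta\Psi^m=m\Psi^m\mp2m\Psi^{m+1}+O_\prec(T^{C\alpha-1/4}),\qquad C=C(n).$$
Integrate downward from $\eta=T^{-1/2}$, by descending induction on $m$ starting from (3.1). We obtain $\Psi\prec T^{C\alpha}(\eta\sqrt T+T^{-1/4})$. Choose $C\alpha\le1/20$. Then $\Psi\prec T^{-1/5}$ for $\eta\le T^{-3/4}$.

By (2.1), it remains to bound $T^{-1}\mathbf X(\rho(\omega)\otimes\rho(\omega'))\mathbf X$ for $T^{-1}\le\omega\le\omega'\le2$. If $\omega'\le T^{-3/4}$, use $\rho(\omega)\lesssim(\omega'/\omega)\rho(\omega')$ and the bound on $\Psi(\omega')$. Otherwise, use $\rho(\omega')\lesssim T^{3/4}$ and Proposition 3.4. ∎

## 4. Smoothed spectral projectors

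### 4.1 The estimates

In Sections 4 and 5, $c$ is defined by $T=N^{10c}$. Set
$$\beta=\frac c{100},\qquad\varepsilon=N^{\beta-c},\qquad\theta=N^{-\beta/2}\varepsilon,\qquad y=N^{\beta/4}\varepsilon,\qquad\lambda=N^{\beta/2}\varepsilon .$$
Fix an integer $\ell\ge100/\beta$, then a large integer $j$. Finally let $\Theta=N^\kappa$, where $\kappa>0$ is very small and $TN^{c-1}$ is an integer power of $\Theta$. We write $X\prec_\Theta a$ for $X\prec\Theta^Ca$, with $C$ independent of $\kappa$.

At a scale $\eta$, let $s=\langle A\rho(\eta)\rangle/\langle\rho(\eta)\rangle$. This vector is the mean velocity of the spectral window. From now on, *$A_a$ is replaced by $A_a-s_a$* in the definitions of $S$, $\mathbf K$, $U_h$ and $\partial$. The vector $s$ is held fixed when differentiating. Formula (2.2) and Lemma 2.3 remain valid.

Put $W=N\eta$, $R=R_\eta$, $\mathbf R=R\otimes R$ and $D=\sqrt{\Theta\eta}\,\partial$. Put also
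$$S^\circ[X]=S[X]-\langle X\rangle,\qquad\sigma(\omega)=\langle A(1+2G(\omega))\rangle,$$
$$|||X|||=\|R_{\Theta\eta}XR_{\Theta\eta}\|_\ell+W^{-1/2}\|RXR\|_2 .$$
Note that $\operatorname{Re}\sigma(\eta)=0$. Define $e_{x,a}\in\mathcal H_k$ by $u^x(a)=\sqrt N\langle u,e_{x,a}\rangle$.

**Theorem 4.1.** *Let $\eta=T^{-1}\Theta^{-n}\ge N^{c-1}$, with $n\ge0$ an integer. The following estimates hold for all the operators $e^{iE}U$. Here $\omega\ge\eta$, $i\le2j$, the points $a,b\in\mathbb C$ are fixed, and each $G_m$ is $1$, $G(\omega_m)$ or $G(\omega_m)^*$ with $\omega_m\ge\eta$.*

- **(H1)** $\langle G(\omega)\rangle\prec N^{\beta/3}\varepsilon$.
- **(H2)** $|||S^\circ[D^iG(\omega)]|||\prec y$.
- **(H3)** $\mathbf R\mathbf K^\circ D^i(G_1\otimes G_2)\mathbf K^\circ\mathbf R\prec\lambda^2$, in both cases.
- **(H4)** $N^{-2}\operatorname{Tr}\mathbf K^\circ(G_1\otimes G_2)\mathbf K^\circ(G_3\otimes G_4)\prec\varepsilon^4$, in case $+$.
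- **(H5)** $\partial_\omega\sigma(\omega)\prec\theta\omega^{-1/2}$.
- **(H6)** $\int|\langle G(\omega)e_{x,b},e_{x,a}\rangle|\,dx\prec N^{-c/4}$.

We argue by induction on $n$. There are boundedly many steps, so the losses hidden in $\prec$ are harmless. In Sections 4.2 and 4.3, we assume (H1)–(H6) at a scale $\eta$.

### 4.2 First consequences

Write $\operatorname{tr}=W^{-1}\operatorname{Tr}$, and set
$$B_a=\eta^{-1/2}RA_aR,\qquad\Phi[X]=\sum B_aXB_a,\qquad\Phi^\circ[X]=\Phi[X]-\operatorname{tr}(R^2X)R^2,$$
$$\mathbf B=\eta^{-1}\mathbf R\mathbf K^\circ\mathbf R,\qquad\Gamma_{ab}=\operatorname{tr}B_aB_b .$$
In case $-$, we have $\mathbf B=\Phi^\circ$. The two versions of $\mathbf B$ have the same entries. By (2.1) and (H1)–(H4),
$$\operatorname{tr}R^2\prec1,\qquad\Phi[1]\prec1,\qquad\mathbf B\prec\lambda,\qquad\|\mathbf B\|_2\prec W\varepsilon^2.\tag{4.1}$$

The matrix $W\Gamma$ has the same nonzero eigenvalues as $X\mapsto\sum B_a\operatorname{Tr}(B_aX)$. This map is $X\mapsto W^{-1}R^2XR^2$ plus a rearrangement of $\mathbf B$. Since $W^{-1}\le N^{-\beta}\varepsilon$, we get
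$$\Gamma\prec\varepsilon^2,\qquad\|\Gamma\|_2\prec N^{-\beta}\varepsilon.\tag{4.2}$$

Let $u,u'$ be unit vectors in the tensor product of $\mathcal H_k$ with any Hilbert space. Testing $\sum B_a\otimes B_a$ on $u\otimes u'$ and $u'\otimes u$ gives
$$\sum_a|\langle B_au,u'\rangle|^2\prec\lambda.\tag{4.3}$$
By interpolation, $\Phi^\circ$ has norm $\prec\lambda^{2/\ell}$ on the Schatten class of order $\ell$. Integrating (H5) gives $s\prec\theta$, so $|||S^\circ[1]|||\prec y$.

Let $h$ be Gaussian with variance $t\le2\eta$. Lemma 2.3, at the scales $k^\epsilon\eta$, gives $R_\eta(U_h)R^{-1}\prec1$. Let $g$ denote any matrix $\eta R^{-1}YR^{-1}$, where $Y$ is $1$, $G$, $1+G$ or an adjoint, evaluated at $U_h$ and at some $\omega\ge\eta/\Theta$. Different occurrences of $g$ may denote different matrices. Then $g\prec_\Theta1$, and for $Y\ne1$ formula (2.2) reads
$$\sqrt\eta\,\partial_ag=\pm i\,gB_ag,\qquad\eta(\Delta-\partial_\omega)g=-g(RZR)g,\qquad Z=S^\circ[1+2G]+2\langle G\rangle,\tag{4.4}$$
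with $Z^*$ in place of $Z$ for adjoints.

**Lemma 4.2.** *At these points $U_h$,*
$$|||S^\circ[D^iG]|||\prec N^{\beta/8}\varepsilon\quad(j\le i\le2j),\qquad\mathbf B\,D^{2j}(g\otimes g)\,\mathbf B\prec N^{\beta/8}\varepsilon\lambda .$$

*Proof.* By (4.4), we must estimate $\mathcal L(\mathcal W)$, where $\mathcal W=gB_{h_1}g\cdots B_{h_j}g$, and $\mathcal L(\mathcal W)$ is $\Phi^\circ[X\mathcal WY]$ or $\mathbf B(X\mathcal WY\otimes Y')\mathbf B$. The matrices $X,Y,Y'\prec_\Theta1$ contain the remaining letters. The Hilbert–Schmidt norm is treated as the operator norm of a column vector.

Suppose first that one letter is replaced by $\Xi'=\eta^{-1/2}R\Xi R$. Absorb the others into $X$ and $Y$. Then
$$\mathbb E\,\Phi[X\Xi'Y]\Phi[X\Xi'Y]^*=\sum_{a,b}\operatorname{tr}(R^2YB_aB_bY^*)\,B_aXR^2X^*B_b\le\|RY\|^2\|\Gamma\|\,\Phi[XR^2X^*].$$
This has norm $\prec_\Theta\varepsilon^2$ and trace $\prec_\Theta W\varepsilon^2$. The other variance in (T1) is similar, and $\operatorname{tr}(R^2X\Xi'Y)\prec_\Theta W^{-1}$.

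For the second map $\mathcal L$, both variances are $\prec_\Theta\lambda^2\|\operatorname{tr}_1\mathbf B^2\|$, where $\operatorname{tr}_1$ is $\operatorname{tr}$ in the first factor. Moreover $\operatorname{tr}_1\mathbf B^2\prec\|\Gamma\|\|\Phi[1]\|+W^{-2}\prec\varepsilon^2$. So, with this replacement, the two bounds are $\varepsilon$ and $\varepsilon\lambda$, up to $\Theta^C$.

In general, pass to complex letters and compute the moment of order $2\ell$ as in Lemma 3.3. Each letter contributes a sum of tensor powers $\Phi^{\otimes\ell}$. Expand $\Phi=\mathbb E\,\Xi'\otimes\bar\Xi'+\Phi^\circ$. The terms in which every letter has a factor $\Phi^\circ$ are $\prec_\Theta N^{C\ell}\lambda^j$. This is negligible for $j$ large.

In any other term, one letter is replaced by copies of $\Xi'$ in all $2\ell$ factors. Write the remaining factors $\Phi^\circ$ as differences of covariances, and apply Hölder's inequality. The total loss is $\Theta^CN^{2/\ell}\le N^{\beta/8}$. ∎

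### 4.3 Passing to the next scale

Condition on $U$. Let $F(U,\omega)$ be a polynomial in resolvents, with parameters $\omega=(\omega_m)$, and write $\partial_\omega=\sum\partial_{\omega_m}$. We work in the domain
$$0\le t\le2\eta,\qquad\omega_m\ge\max(\eta/\Theta,\ \eta-t/2).$$
By (T3) and the heat equation along the lines $\omega+t/2=\text{const}$,
$$\|F(U_h,\omega)-F(U,\omega+t/2)\|_{L^q}\lesssim\Theta^{-1/2}\sup\|DF\|_{L^q}+\eta\sup\|(\Delta-\partial_\omega)F\|_{L^q}.\tag{4.5}$$
The suprema are over the part of the domain with times at most $t$, and $q$ is arbitrarily large. We call the two terms the *fluctuation* and the *drift*. For now, $R$ and $s$ keep their old values.

**Estimates (H1) and (H2).** Let $m(t)$ be the supremum of $|\mathbb E\langle G\rangle|$. Let $y(t)$ be the supremum of the $L^q$ norms in (H2), for $i\le2j$.

We have $\langle G\rangle=\operatorname{tr}R^2g$. By (4.2), its fluctuation and its derivatives $D^i\langle G\rangle$, $i\ge1$, are $\prec_\Theta\varepsilon$. Use (4.4), the identity $G(1+G)=-\partial_\omega G$, and (T4) on $[\omega,2\omega]$. This gives
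$$m(t)\prec N^{\beta/3}\varepsilon+\Theta^C\big(y+y(t)+m(t)^2\big).$$

The drift of $RS^\circ[D^iG]R$ is the $D^i$ derivative of
$$-\Phi^\circ\big[g\,RS^\circ[1+2G]R\,g\big]+2\langle G\rangle\,\eta\partial_\omega RS^\circ[G]R .$$
Its fluctuation involves only the level $i+1$, and the top levels are bounded by Lemma 4.2. Descending in $i$, we obtain
$$y(t)\prec y+\Theta^C\big(\lambda^{2/\ell}+\varepsilon+m(t)\big)y(t).$$
By continuity in $t$, $m(t)\prec N^{\beta/3}\varepsilon$ and $y(t)\prec y$. Returning to (4.5), we also get
$$|||S^\circ[D^iG(U_h,\omega)-D^iG(U,\omega+t/2)]|||\prec\Theta^{-1/2}y.\tag{4.6}$$

**Estimate (H6).** Let $X$ be independent of $h$. By (4.3), the fluctuation of $\operatorname{Tr}Xg$ is $\prec_\Theta\sqrt\lambda\|X\|_1$. Its drift is $\prec_\Theta\|RZR\|\|X\|_1$. Therefore
$$\operatorname{Tr}X\big(g(U_h,\omega)-g(U,\omega+t/2)\big)\prec N^{-c/3}\|X\|_1.\tag{4.7}$$
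This propagates (H6), since $\eta^{-1}\int\|Re_{x,a}\|^2dx=\operatorname{tr}R^2\prec1$.

**Estimate (H5).** Up to a constant, $\sigma_a=2\sqrt\eta\operatorname{tr}B_ag$. The fluctuation of this vector is $\prec_\Theta\sqrt\eta\,\|\Gamma\|_2$. Its drift is $\prec_\Theta\sqrt{\eta\|\Gamma\|/W}\,\|RZR\|_2$. Both are $\prec_\Theta\sqrt\eta\,N^{-\beta}\varepsilon$. With (T4), this propagates (H5).

We next use the identities
$$G(\omega)G(\omega')^*=\frac{1+G(\omega)+G(\omega')^*}{e^{\omega+\omega'}-1},\qquad G(\omega)(1+G(\omega'))=\frac{G(\omega)-G(\omega')}{1-e^{\omega-\omega'}} .$$
Together with (T4), the bounds just proved and $\operatorname{Re}\sigma(\eta)=0$, they give
$$W^{-1/2}\|\Phi^\circ[D^i(gR^2g)]\|_2\prec_\Theta y,\qquad v:=\big(\operatorname{tr}B_agR^2g\big)_a\prec_\Theta\theta.\tag{4.8}$$

**Estimate (H3).** The quantity is $\mathbf B\,D^i(g\otimes g)\,\mathbf B$. In its drift, the terms containing $Z$ are $\prec_\Theta\lambda^2N^{\beta/3}\varepsilon$. The other term is
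$$\pm2\,\mathbf B\,D^i\Big[(g\otimes g)\Big(\sum B_a\otimes B_a\Big)(g\otimes g)\Big]\mathbf B .$$
The middle sum is $\mathbf B$ plus a reference part. The factor $\mathbf B$ contributes $\prec_\Theta\lambda^3$. The reference part contributes $\prec_\Theta\lambda^2/W$ in case $+$, and $\prec_\Theta y^2$ in case $-$, by (4.8). All these terms are smaller than $\lambda^2$. Descending in $i$ from Lemma 4.2 propagates (H3).

**Estimate (H4).** View $\mathbf B$ as a tensor with four legs. Up to transpositions, the quantity is $W^{-2}\langle(g\otimes g\otimes g\otimes g)\mathbf B,\mathbf B\rangle$. By (4.3), its fluctuation is $\prec_\Theta\sqrt\lambda\,\varepsilon^4$.

In the drift, either $RZR$ acts on one leg, or $\sum B_a\otimes B_a$ acts on two legs. All contributions are $\prec_\Theta\lambda\varepsilon^4$, except those of the reference part of case $-$. These are bounded by $W^{-3}$ times squared norms of contractions of $\mathbf B$ with matrices $gR^2g$.

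Such a contraction is either $\Phi^\circ[gR^2g]$ or $W\sum v_aB_a-W^{-1}R^2gR^2gR^2$. By (4.2) and (4.8), the total is
$$\prec_\Theta W^{-2}y^2+\theta^2\varepsilon^2+W^{-4}\lesssim N^{-\beta}\varepsilon^4 .$$
This propagates (H4).

**Updating $s$.** Take $t=2\eta$ and $\eta'=\eta/\Theta$. The proof of (H5) shows that the velocity $s'$ of $U_h$ at the scale $\eta'$ satisfies $s'-s\prec\theta\sqrt\eta$. Replacing $s$ by $s'$ changes $B_a$ into $B_a-d_aR^2$, with $d\prec\theta$.

The tensor $\mathbf B$ changes by $\prec\theta$ in operator norm, and by $\prec W\theta\varepsilon$ in Hilbert–Schmidt norm. Up to $\Theta^C$, the quantities in (H2)–(H5) change by
$$N^{1/\ell}\theta,\qquad\lambda\theta,\qquad\theta\varepsilon^3,\qquad\theta\sqrt\eta\,N^{\beta/3}\varepsilon/\omega .$$
All these changes are admissible.

**Updating $R$.** The new larger weight is $R_\eta(U_h)$, and $R_\eta(U_h)R_{\Theta\eta}^{-1}\prec1$. The new smaller weight is $R'=CR$, with $C\prec1$. So the only point to check is the Hilbert–Schmidt part of (H2), whose normalization has grown by $\Theta^{1/2}$.

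By (2.1) and (4.7), $\operatorname{Tr}C^*CX\prec\Theta^{-1}\operatorname{Tr}X$ for every $X\ge0$ independent of $h$. Take $X=YY^*$, with $Y=RS^\circ[D^iG(U,\omega+\eta)]R$. Then $\|CYC^*\|_2\prec\Theta^{-1/2}\|Y\|_2$. The remaining part has the same gain, by (4.6).

**All phases.** Starting from $e^{iE}U$, we have proved the estimates at the scale $\eta'$ for $e^{iE'}Ue^{iA_h}$, where $A$ now denotes the original uncentred operators and $E'=E-s(E)\cdot h$. The map $E\mapsto E'$ is a continuous circle map of degree one, so it is onto. Quasi-invariance gives the estimates for all $e^{iE'}U$.

### 4.4 The first scale

Let $\eta=T^{-1}$. Bessel's inequality gives $|\langle AX\rangle|\lesssim M^{-1/2}\operatorname{hs}(X)$ for the uncentred $A$. So $s$ and $\partial_\omega\sigma$ are $O(T^CM^{-1/2})$. This gives (H5). As in the updating step, it also lets us take $s=0$ in the other estimates.

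Estimate (H1) follows from Theorem 3.2(1). Estimate (H4) follows from $\operatorname{hs}(\mathbf K^\circ)^2\lesssim1/M$. Proposition 3.4 gives $\Phi[1]\prec1$, so $D^ig\prec_\Theta1$. Then (H3) follows from Proposition 3.5.

For $i=0$, (H2) follows from Proposition 3.4 and Theorem 3.2(1). For $i\ge1$, Lemma 2.3 and (T4) transfer two bounds to the derivatives, with a loss $\Theta^C$: the bound on $\operatorname{hs}(S[G])$, and the bound on $\sum_{t\ge T^\alpha}e^{-\omega t}S[U^t]$. For $t<T^\alpha$, we have directly $D^iU^t\prec(\sqrt{\Theta\eta}\,T^\alpha)^i$.

Finally, for $\xi$ reduced modulo $N$, the function $x\mapsto\langle O_\xi e_{x,b},e_{x,a}\rangle$ is $e_\xi$ times a constant $O(e^{-|\xi|^2/N})$, up to $O(k^{-\infty})$. For $|\xi|\le k^{3/5}$, the map $S$ multiplies $O_\xi$ by at least $1/2$. Hence
$$\int|\langle U^te_{x,b},e_{x,a}\rangle|^2dx\lesssim\operatorname{hs}(S[U^t])^2+O(k^{-\infty}).$$
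This gives (H6) and completes the proof of Theorem 4.1. ∎

## 5. The eigensections

We prove Theorem 2.1. Apply Theorem 4.1 at $\eta_*=N^{c-1}$, and keep the centring $s$ of that scale. Put $W_*=N^c$ and
$$L=\lfloor W_*^{1/1000}\rfloor,\qquad w=L^2\eta_*,\qquad t=L^4\eta_*,\qquad\eta=L^{12}\eta_* .$$
Let $h$ be standard Gaussian. By the last step of Section 4.3, it suffices to fix a phase $E$ in a net, absorb it into $U$, and treat the eigenvectors $u$ of $U_{\sqrt th}$ with eigenvalue $e^{ix_0}$, $|x_0|\le N^{-10}$. We condition on $U$, and we may assume that $-1$ is not one of its eigenvalues.

### 5.1 Spectral blocks

Let $P$ be the spectral projector of $U$ on the angles $|\vartheta|\le L^8\eta$, and let $Q=1-P$. Cut this interval into pieces $I$ of length $L\eta_*$. Denote their projectors by $P_I$ and their ranks by $d_I$.

The function $1_I$ differs from its Poisson smoothing at the scale $\eta_*$ by $O\big(\eta_*/(\eta_*+\operatorname{dist}(\vartheta,\partial I))\big)$. So (H1) and (H6), for all phases, give $d_I\asymp LW_*$ and
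$$\int\Big|\frac N{d_I}\langle P_Ie_{x,b},e_{x,a}\rangle-e^{a\bar b-|a|^2/2-|b|^2/2}\Big|\,dx\prec L^{-1}.\tag{5.1}$$

### 5.2 Reduction to the Gaussian unitary ensemble

Write $U=e^{i\vartheta}$. Set $\mathsf D=2\tan(\vartheta/2)$ and
$$\mathsf V=2\tan\big((\sqrt tA_h-x_0)/2\big)=\sqrt tA_h+O_\prec(t^{3/2}).$$
The eigenvalue equation becomes $(\mathsf D+\mathsf V)u'=0$, where $u=(1-i\mathsf V/2)u'$. Thus $u-u'\prec\sqrt t$.

From now on, $R$, $B_a$, $\Phi$ and $\operatorname{tr}$ refer to the scale $\eta$. We still have $\Phi[1]\prec1$, by (H2). By (4.1) at the scale $\eta_*$, the norm of $\Phi^\circ$ on Hilbert–Schmidt operators is $\prec L^{12}W_*^{-0.98}$. Consequently
$$\Phi^\circ[X]\prec L^{-8}\quad\text{whenever}\quad\|X\|_2\prec L^{10}\sqrt{W_*}.\tag{5.2}$$

Write $\mathsf D^{-1}Q=\eta^{-1}Rg_0R$, so that $g_0=O(1)$. Since $\eta^{-1}R\mathsf VR\prec L^{-4}$, a Neumann series inverts $Q(\mathsf D+\mathsf V)Q$. With $u_0=Pu'$, we obtain
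$$(\mathsf D+P\mathsf VP-\Sigma)u_0=0,\qquad Qu'\prec L^{-8}\|R^{-1}u_0\|,$$
where $R\Sigma R=t\,PB_hg_0B_hP+O_\prec(tL^{-4})$.

**Lemma 5.1.** *We have $R\Sigma R=tbR^2P+O_\prec(\eta_*)$, where $b=\operatorname{tr}R^2g_0\prec1$.*

*Proof.* The mean of $B_hg_0B_h$ is $bR^2+\Phi^\circ[g_0]$. The matrix $g_0-\eta R^{-1}\operatorname{Im}G(\eta)R^{-1}$ is $O(1)$ on the range of $P$ and $O(\eta^2/\vartheta^2)$ elsewhere. So (5.2) and (H2) give $\Phi^\circ[g_0]\prec L^{-8}$.

By (T3), the fluctuation is controlled by $PB_hY$, where $Y=g_0B_{h'}P$. Apply (T1) in $h$. By (5.2), and since $RQ=O(L^{-4})$,
$$Y^*\Phi[P]Y\prec\|RY\|^2+L^{-8}\prec L^{-8},\qquad\Phi[YY^*]\prec\operatorname{tr}(R^2YY^*)+L^{-8}.$$
The last trace is a nonnegative quadratic form in $h'$. Its mean is $\operatorname{tr}(g_0R^2g_0\Phi[P])\prec\operatorname{tr}(R^4Q)+L^{-8}\prec L^{-8}$. So the fluctuation is $\prec L^{-4}$, and $tL^{-4}=\eta_*$. ∎

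The covariance operator of $\sqrt tPA_hP$ is $(t/N)\mathcal C$, where
$$\|\mathcal C-1\|_2=N\|(P\otimes P)\mathbf K^\circ(P\otimes P)\|_2\prec L^{40}W_*^{0.02}.$$
Since $\|\mathcal C^{1/2}-1\|_2\le\|\mathcal C-1\|_2$, we can couple $P\mathsf VP$ with a GUE matrix $\mathsf G$ of entry variance $t/N$ on the range of $P$, with an error $\prec\eta_*$. Note that $\mathsf G\prec\eta$.

Let $\tilde{\mathsf D}$ be constant on each block, with $\tilde{\mathsf D}-\mathsf DP=O(L\eta_*)$. Put $\mathsf H=\tilde{\mathsf D}+\mathsf G-tb$, and let $\Pi$ be its spectral projector on $[-w,w]$. We have shown that
$$\mathsf Hu_0=R^{-1}e+O_\prec(L\eta_*),\qquad e\prec\eta_*\|R^{-1}u_0\| .$$
Since $R^{-1}P=O(L^4)$, this gives $\mathsf Du_0\prec\eta$, and hence $R^{-1}u_0\prec1$. Similarly $R^{-1}\mathsf H^{-1}(P-\Pi)\prec w^{-1}$. Thus $(P-\Pi)u_0\prec L^{-1}$.

Therefore *every eigenvector under study lies within $O_\prec(L^{-1})$ of the range of $\Pi$*.

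### 5.3 Concentration

**Lemma 5.2.** *W.o.p., $\operatorname{rank}\Pi\lesssim L^2W_*$ and $\|P_I\Pi\|\lesssim L^{-1}$ for all $I$.*

*Proof.* Let $\mathsf R=(\mathsf H-iw)^{-1}$ and $\zeta=tb+iw+(t/N)\mathbb E\operatorname{Tr}\mathsf R$. Gaussian concentration gives $\operatorname{Tr}\mathsf R-\mathbb E\operatorname{Tr}\mathsf R\prec L^8/\eta_*$. Gaussian integration by parts then gives
$$\mathbb E\operatorname{Tr}\mathsf R=\operatorname{Tr}(\tilde{\mathsf D}-\zeta)^{-1}+O(L^{30}/\eta_*),$$
and the error is $o(N)$. Since $\operatorname{Im}\zeta\ge w$ and $d_I\asymp N|I|$, the right side is $O(N\log N)$. Hence $\zeta\prec t$, and therefore $\operatorname{Im}\operatorname{Tr}\mathsf R\asymp N$. This bounds the rank.

Let $\mathsf R'$ be the resolvent with the block $I$ removed. By interlacing, $\operatorname{Im}\operatorname{Tr}\mathsf R'=\operatorname{Im}\operatorname{Tr}\mathsf R+O(d_I/w)\asymp N$.

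The block $\mathsf G'=(P-P_I)\mathsf GP_I$ is independent of $\mathsf R'$, and $d_I\|\mathsf R'\|=O(N/L)$. Gaussian concentration and a net in the block give $\mathsf G'^*(\operatorname{Im}\mathsf R')\mathsf G'\gtrsim t$. Schur's formula yields $\|P_I\mathsf RP_I\|\lesssim1/t$. So $\|P_I\Pi\|^2\lesssim w/t=L^{-2}$. ∎

The law of $\mathsf H$ is invariant under conjugation by $\mathsf U=\bigoplus\mathsf U_I$, with independent Haar unitaries $\mathsf U_I$. Fix $\Pi$ as in Lemma 5.2, and a unit vector $v$ in its range.

The function $\mathcal F$ is Lipschitz on $\mathcal H_k$, uniformly in $k$. The components of $\mathsf Uv$ are independent and uniform on spheres of radius $O(1/L)$ and dimension $\asymp LW_*$. Concentration on a product of spheres gives
$$\mathbb P\big(|\mathcal F(\mathsf Uv)-\mathbb E\mathcal F(\mathsf Uv)|>L^{-1/3}\big)\le2\exp(-L^{7/3}W_*/C).$$

Replace each component by a Gaussian vector with the same covariance. This changes the mean by $O((LW_*)^{-1/2})$. The values at the points $a_i$ are then jointly Gaussian, and (5.1) gives their covariance. Thus $\mathbb E\mathcal F(\mathsf Uv)-\mathcal F_\infty\prec L^{-1/2}$.

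The unit sphere of the range of $\Pi$ has an $N^{-1}$-net with $\exp(CL^2W_*\log N)$ points. A union bound shows that, w.o.p., $\mathcal F-\mathcal F_\infty=O(L^{-1/3})$ on the unit sphere of the range of $\mathsf U\Pi\mathsf U^*$. This projector has the law of $\Pi$. With Section 5.2, this proves Theorem 2.1. ∎

## 6. Proof of Lemma 3.1 and Theorem 3.2

In this section, $A_a$ has its original meaning, and $c,C$ denote positive constants depending only on $\Lambda$.

The operators $T_k(H_t)$ and $T_k(V)$ are Weyl quantizations of heat regularizations of $H_t$ and $V$, which obey the same bounds. Let $\phi$ be the corresponding classical map, or its lift to $\mathbb R^2$. It is $C^2$-close to $\Lambda$, uniformly in $k$.

### 6.1 An escape function

Let $(\zeta_u,\zeta_s)$ be eigencoordinates of $\Lambda$, scaled so that nonzero lattice points are far from $0$. Choose a smooth odd nondecreasing function $\mu$, equal to $\pm1$ outside $[-1,1]$, with $\mu'(0)>0$. For $|\zeta|\ge2$, put
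$$\mathsf g(\zeta)=\mu(\log|\zeta_s/\zeta_u|)\log|\zeta|,$$
and extend it smoothly. The vector field $\mathcal Y=\zeta_u\partial_u-\zeta_s\partial_s$ satisfies
$$\mathcal Y\mathsf g=-2\mu'\log|\zeta|+\mu\,\frac{\zeta_u^2-\zeta_s^2}{|\zeta|^2}\le-c\,\mathsf d(\zeta),\qquad\mathsf d:=1+|\zeta||\nabla\mathsf g|.\tag{6.1}$$

*Proof of Lemma 3.1.* Work on traceless matrices, in the basis $(O_\zeta)$. The commutator with $kT_k(H_t)$ sends $O_\zeta$ to a combination of the $O_{\zeta+\xi}$, with coefficients bounded by
$$2k|\hat H_t(\xi)\sin(\pi\xi\wedge\zeta/N)|\lesssim|\hat H_t(\xi)||\xi||\zeta| .$$
The same holds for $V$. These coefficients also define a unitary evolution on $\ell^2(\mathbb Z^2\setminus0)$. Composing it with $\zeta\mapsto\Lambda\zeta$ gives a lift $\mathcal A$ of $\operatorname{Ad}U$.

Taylor's formula for $|\xi|\le|\zeta|^{1/4}$, and a trivial bound otherwise, give
$$|\zeta|\,\big|e^{\mathsf g(\zeta+\xi)-\mathsf g(\zeta)}-1\big|\lesssim|\xi|^C\sqrt{\mathsf d(\zeta)\mathsf d(\zeta+\xi)} .$$
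During the evolution, transport the weight $e^{\mathsf g}$ along $\mathcal Y$ to $e^{\mathsf g\circ\Lambda}$. For $s_*$ large and $\epsilon_*$ small, (6.1) dominates the symmetric part of the conjugated generator. So $\mathcal A$ has norm at most $e^{-c}$ for the weight $e^{\mathsf g}$. The multiplier $\boldsymbol\chi$ has norm at most one.

Let $\psi$ be a Lipschitz cutoff to $|\zeta|\le cN$, viewed as a map into $\ell^2(\mathbb Z^2)$. Measure $|\zeta|$ modulo $N$. The coefficient bound and Duhamel's formula give
$$\||\zeta|\operatorname{Ad}U\,Y\|\le C\||\zeta|Y\|,\qquad\|(\psi\operatorname{Ad}U-\mathcal A\psi)Y\|\le CN^{-1}\||\zeta|Y\| .$$
Also $|\zeta|\chi(\zeta/N)\lesssim Nr^{1/4}$, and $e^{\pm\mathsf g}\lesssim N$ on the support of $\psi$. Hence
$$\|\mathcal E-\Omega\|\lesssim l'C^lr^{1/4}+N^2e^{-cll'} .$$
Choose $l$ with $C^l\asymp r^{-1/8}$, and then $l'$ large. The bound becomes $O(r^{1/8})$. The same argument allows $\boldsymbol\chi^{1/2}$ at both ends, so concatenating such products gives any power of $k^{-1}$. ∎

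### 6.2 Propagation along one orbit

Let $\psi_0(t)$ be the Fejér kernel of order $\lceil r^{-4}\rceil$ and mass one, centred at $t=1/2$. Let $U^f$ be obtained by replacing $H$ with $H+k^{-1}\psi_0(t)f(x)$. Here $f$ is a complex trigonometric polynomial whose degree and $\ell^1$ norm of coefficients are at most $k^{\delta/2}$. We assume $|\operatorname{Im}f|\le C_1$, where $C_1$ is a constant larger than one plus the logarithm of the expansion rate. The map $\phi$ is not changed.

Lift the operators to $L^2(\mathbb R)$. Let $(\gamma_i)$ be an orbit of $\phi$ in $\mathbb R^2$. Let $V_i$ be $U^f$ recentred at $\gamma_i$ and $\gamma_{i+1}$, and rescaled by $\sqrt\hbar$, where $\hbar=1/2\pi N$. Let $\phi_i$ be the map $\phi$ recentred and rescaled in the same way. Let $M_i$ be the metaplectic operator of $d\phi(\gamma_i)$.

Denote the coherent states by $\mathsf e_\zeta$. Let $\mathcal B$ be the space with norm $\|e^{p\mathsf g(\zeta)}\langle u,\mathsf e_\zeta\rangle\|_{L^2(d\zeta)}$, where $p$ is a large constant. The Lagrangian distributions of the unstable and stable lines at $\gamma_i$ define $v_i\in\mathcal B$ and $v_i^*\in\mathcal B^*$. We normalize them by $v_i^*(v_i)=1$.

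**Lemma 6.1.** *For $t\le2T^2$, we have, in the operator norm of $\mathcal B$,*
$$V_{t-1}\cdots V_0=\mathsf a\,\big(v_t\otimes v_0^*+O(k^{-1/10}+e^{-ct})\big),\qquad|\mathsf a|\asymp J^{-1/2}\exp\int\psi_0\operatorname{Im}f .$$
*Here $J$ is the unstable Jacobian of $\phi^t$ at $\gamma_0$, and the integral is along the trajectory. If boundedly many $O_\xi$ with $|\xi|\le2M$ are inserted, the main term is multiplied by the corresponding values $e_\xi(\gamma_i)$.*

*Proof.* We use the fixed-time propagation of coherent states [CR]. Up to a phase and the damping factor, $V_i\mathsf e_\zeta$ is a squeezed state centred at $\phi_i(\zeta)$, with an error $O(k^{\delta-1/2})$ in any given Schwartz seminorm. The proof, by the Taylor and Duhamel formulas, uses finitely many derivatives of $(H,V)$. This fixes $s_*$ in terms of $p$. We retain two consequences:

- $|\langle V_i\mathsf e_\zeta,\mathsf e_{\zeta'}\rangle|\lesssim\langle\zeta'-\phi_i(\zeta)\rangle^{-p'}$, with $p'\gg p$;
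- on coherent states with $|\zeta|\le k^{1/100}$, the operator $V_i$ is a scalar multiple of $M_i$, up to $O(k^{-1/4})$ relative to the weight.

The operator $M_i$ transports $v_i$ and $v_i^*$ with the inverse square root of the expansion factor. Hence, for scalars $\mathsf a_i$ whose product is as stated,
$$V_iv_i=\mathsf a_iv_{i+1}+O(k^{-1/5}),\qquad v_{i+1}^*V_i=\mathsf a_iv_i^*+O(k^{-1/5}).\tag{6.2}$$

Consider a product of $n$ operators $M_i$, with expansion $J_n$. In coordinates along the invariant lines at both ends, its kernel is bounded by
$$CJ_n^{-1/2}\exp\big(-c|\zeta_s'-\zeta_s/J_n|^2-c|\zeta_u-\zeta_u'/J_n|^2\big).$$
On the graph of the linear map, the ratio of the weights is $O\big((1+|\zeta_s|+|\zeta_u'|)^{-p}+J_n^{-p}\big)$. After multiplication by $J_n^{1/2}$ and a phase, the kernel approaches that of $v_n\otimes v_0^*$ locally uniformly. By Schur's test, the convergence holds in operator norm.

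By (6.1), $\mathsf g\circ\phi_i\le\mathsf g-c$ at infinity. So the part of $V_{n-1}\cdots V_0$ coming from sufficiently large $\zeta$ has norm at most $(Ce^{-cp})^n$, with $C$ independent of $p$. The same holds for the linear product.

Choose $p$ large, then $n$ large. For $k$ large, any product of $n$ consecutive $\mathsf a_i^{-1}V_i$ is within $1/4$ of its rank one limit. By (6.2), these operators preserve the splittings $\mathbb Cv_i\oplus\ker v_i^*$ up to $O(k^{-1/5})$. The formula follows, with an error $O(tk^{-1/5}+e^{-ct})$.

Finally, the recentred $O_\xi$ is $e_\xi(\gamma_i)$ times a translation of size $O(k^{\delta-1/2})$. This translation is bounded on $\mathcal B$, and fixes $v_i$ and $v_i^*$ up to $O(k^{-1/5})$. ∎

### 6.3 Reduction to a sum over orbits

**The orbit expansion.** The coherent state kernel of a strand on $\mathbb T$ is the sum of its kernels on $\mathbb R^2$ over the lifts $x'$ of the final point. By cone invariance, each pair $(x,x')$ determines a unique orbit with
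$$x=\gamma_0+a\,\mathbf e_u,\qquad x'=\gamma_t+b\,\mathbf e_s ,$$
where $\mathbf e_u,\mathbf e_s$ are the eigenvectors of $\Lambda$. The map $(\gamma_0,a,b)\mapsto(x,x')$ has Jacobian $\asymp J$. For real $f$, Lemma 6.1 bounds the corresponding term by
$$CJ^{-1/2}\langle\sqrt ka\rangle^{-p}\langle\sqrt kb\rangle^{-p}.\tag{6.3}$$

For each length $t$, partition $\mathbb T$ into *cells* comparable to Bowen balls of a fixed small radius. A cell has area $\asymp J^{-1}$ by the volume lemma [BR].

Let $\mathsf k(x,x')$ be the sum of (6.3) over the orbits starting in a given cell. For given $x,x'\in\mathbb T$, there are $O(n^4)$ such orbits with $|a|,|b|\le n$. The Cauchy–Schwarz inequality and the change of variables above give
$$N\iint\mathsf k^2\,dx\,dx'\lesssim J^{-1}.\tag{6.4}$$

For a network $\mathcal N$, the quantity $\operatorname{hs}(\mathcal N)^2$ is the integral of its squared kernel, with a factor $N$ for each strand. It thus becomes a sum over *configurations*: one orbit for each strand of $\mathcal N\otimes\bar{\mathcal N}$.

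**The obstructions.** Cut the strands halfway between consecutive positions that belong to different obstructions. Apply Lemma 6.1 to each segment. An obstruction meets at most four segments. If all of them contribute their main term, it contributes its symbol. So the bound (6.3) is multiplied by $|\text{symbol}|+O(k^{-1/10})$ for each obstruction.

**Averaging.** Let $f$ be a standard real Gaussian trigonometric polynomial of degree $\lceil r^{-4}\rceil$, restricted to the event $\|f\|_{L^2}\le r^{-10}$. By quasi-invariance, it suffices to prove Theorem 3.2 for $U^f$, with $(H,V)$ fixed.

Call a position *matched* if its point is within $r$ of a point on a strand of the opposite sign. Let $Y$ be the number of unmatched positions.

Consider the function equal to $-C_1$ near the unmatched positive points, to $C_1$ near the unmatched negative points, and to $0$ elsewhere. Here we use the points at time $1/2$ of the flow of $H$, and neighbourhoods of radius $cr$. Let $f_0$ be its Fejér mean of order $\lceil r^{-4}\rceil$.

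The amplitude of a configuration extends holomorphically in $f$. Shift the Gaussian contour by $if_0$. The density changes by a bounded factor, and Lemma 6.1 gives an additional factor $O(e^{-C_1Y})$. The boundary terms are $O(e^{-1/r})$ times (6.3). They are negligible, since there are only $e^{O(T^2)}$ tuples of cells.

Combining this with (6.4) and the Cauchy–Schwarz inequality, we obtain, up to a negligible term,
$$\mathbb E\operatorname{hs}(\mathcal N)^2\lesssim\sum_{\text{tuples of cells}}\ \prod_{\text{strands}}J^{-1/2}\ \sup\Big[e^{-C_1Y}\prod_{\text{obstructions}}\big(|\text{symbol}|+k^{-1/10}\big)\Big].\tag{6.5}$$
The supremum is over the configurations in the given cells.

### 6.4 Counting configurations

We show that (6.5) is $O(r^{cn-Cd})$.

Choose $\ell_0\asymp\log(1/r)$ so that $r$-close points stay $\sqrt r$-close for $\ell_0$ steps. Extend every orbit by $\ell_0$ steps at both ends, which costs a factor $r^{-Cd}$. Place the strands on disjoint intervals of $\mathbb Z$, and write $x_i$ for the point at position $i$.

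**Patterns.** Let $a_1$ be the first matched position, and let $a_1+\sigma_1$ be a partner. Let $I_1=[a_1,b_1]$ be the longest interval on which $|x_i-x_{i+\sigma_1}|\le\sqrt r$. Then $b_1\ge a_1+\ell_0$. Repeat, starting from the first matched position after $b_1-\ell_0/2$.

We obtain intervals $I_1,\dots,I_m$, with shifts, covering all matched positions. We call these data a *pattern*. There are at most $T^{7m}$ patterns with $m$ intervals.

Join $i\in I_\nu$ to $i+\sigma_\nu$, and call the connected components *classes*. The points of a class lie within $O(T^2\sqrt r)$ of each other. Let $n_1$ be the number of singleton classes. Let $n_3$ be the number of positions in classes of size at least three. Then $n_1\le Y+Cd\ell_0$.

If $a_{\nu+1}\le b_\nu-\ell_0/4$, then $\sigma_{\nu+1}\ne\sigma_\nu$ by maximality. The last $\ell_0/4$ positions of $I_\nu$ then have two partners. Otherwise, the preceding $\ell_0/4$ positions are unmatched or lie in an extension. These zones are disjoint, so
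$$Y+n_3\ge c(m\ell_0+n_1+n_3)-Cd\ell_0.\tag{6.6}$$

**Free positions.** Consider the intervals $I_\nu$, $I_\nu+\sigma_\nu$ and the strands. Suppose that a class $\mathcal C$ contains none of their right endpoints, and that $\mathcal C+1$ contains none of their left endpoints. Then $\mathcal C+1$ is a class. This fails for only $O(m+d)$ classes. So the set $\mathsf F$ of class minima is a union of $O(m+d)$ intervals.

The pattern and the cells of the orbit pieces over these intervals determine the whole tuple of cells, up to boundedly many choices. Let $\varphi\ge c$ be the logarithm of the one-step unstable Jacobian. It is Hölder continuous, so
$$\tfrac12\sum_i\varphi(x_i)\ge\sum_{i\in\mathsf F}\varphi(x_i)-n_1\max\varphi+cn_3-O(1).$$
On each interval of $\mathsf F$, the weights $\exp(-\sum\varphi)$ of the cells are comparable to their areas, and so they sum to $O(1)$. By (6.6), before using the obstructions, a pattern contributes at most
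$$C^mr^{-Cd}e^{-c(m\ell_0+n_1+n_3)}.\tag{6.7}$$

**Using the obstructions.** Call $i$ *regular* if its class has size two and the translate of that class by one is a class. The other positions form $O(m+d)$ intervals, and there are at most $n_1+n_3+O(m+d)$ of them.

For each obstruction, take its positions, the interval $[i,j]$ in case (b), and the two time windows in case (c), all enlarged by $\ell_0$. By separation, these sets are entirely regular for all but
$$C\big(m+d+(n_1+n_3)/\ell_0\big)$$
obstructions. For each regular obstruction, one of the following holds.

- It is an exit whose line joins two partners. The two orbits then stay $\sqrt r$-close, and the symbol is $O(r^{1/4})$.
- It contains a line joining two different classes. In case (a), this is because partners have opposite signs. In case (b), it is because the shift to the partner is constant on $[i,j]$.

In the second situation, the symbol is $O(1/M)$ unless the $q$-coordinates at the two ends agree within $M^{-1/2}$. This is a constraint between two distinct positions of $\mathsf F$, whose $\ell_0$-neighbourhoods lie in $\mathsf F$. Each such neighbourhood meets those of $O(1)$ other constraints. Keep a fixed proportion of the constraints, with no overlaps between different ones, and cut $\mathsf F$ at the ends of their neighbourhoods.

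By hyperbolicity, the cell of each piece determines the constrained points up to $O(r^c)$. So each constraint restricts the cells to a set of relative measure $O(r^c)$. This is clear if the two positions lie in different pieces. If they lie in the same piece, we use the following fact:

$$\text{for }t\ge1\text{, the set }\{|q(\phi^tx)-q(x)|\le\epsilon\}\text{ has relative measure }O(\epsilon)\text{ in every cell of length }t.\tag{6.8}$$

To see this, note that $dq(\mathbf e_u)\ne0$, because $\mathbf e_u$ has irrational slope. So the derivative of $q\circ\phi^t-q$ along $\mathbf e_u$ has size $\asymp J$. This follows from cone invariance for large $t$, and from closeness to $\Lambda$ for bounded $t$.

Thus (6.7) gains a factor $O(r^c)$ for each regular obstruction. Half of the exponential in (6.7) pays for the other obstructions. The total is at most
$$r^{cn-Cd}\sum_m(CT^7r^c)^m\lesssim r^{cn-Cd}.$$
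Apply this to the tensor powers of $\mathcal N$, and use Markov's inequality. This proves Theorem 3.2(2).

For part (1), $S[U^t]$ is a strand with a line joining its two ends. Let the Weyl operators act on the two coherent states. This multiplies (6.3) by $|K(q(\gamma_t)-q(\gamma_0))|+O(k^{-1/10})$, with $p$ lowered by one.

By (6.8), the right side of (6.4) gains a factor $O(1/M)$. The count with $n=0$, applied to tensor powers, gives $\operatorname{hs}(S[U^t])\prec r^{-C}M^{-1/2}\le M^{-1/4}$. ∎

## References

[ABL] M. Abert, N. Bergeron, E. Le Masson, *Eigenfunctions and random waves in the Benjamini–Schramm limit*, arXiv:1810.05601.

[BBH] A. Bandeira, M. Boedihardjo, R. van Handel, *Matrix concentration inequalities and free probability*, Invent. Math. 234 (2023).

[Be1] M. Berry, *Regular and irregular semiclassical wavefunctions*, J. Phys. A 10 (1977).

[Be2] M. Berry, *Semiclassical theory of spectral rigidity*, Proc. R. Soc. A 400 (1985).

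[BR] R. Bowen, D. Ruelle, *The ergodic theory of Axiom A flows*, Invent. Math. 29 (1975).

[BY] P. Bourgade, H.-T. Yau, *The eigenvector moment flow and local quantum unique ergodicity*, Comm. Math. Phys. 350 (2017).

[CES] G. Cipolloni, L. Erdős, D. Schröder, *Optimal multi-resolvent local laws for Wigner matrices*, Electron. J. Probab. 27 (2022).

[CL] L. Charles, Y. Le Floch, *Quantum propagation for Berezin–Toeplitz operators*, arXiv:2009.05279.

[CR] M. Combescure, D. Robert, *Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow*, Asymptot. Anal. 14 (1997).

[FND] F. Faure, S. Nonnenmacher, S. De Bièvre, *Scarred eigenstates for quantum cat maps of minimal periods*, Comm. Math. Phys. 239 (2003).

[FRS] F. Faure, N. Roy, J. Sjöstrand, *Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances*, Open Math. J. 1 (2008).

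[FT] F. Faure, M. Tsujii, *Prequantum transfer operator for symplectic Anosov diffeomorphism*, Astérisque 375 (2015).

[Ha] J. Hannay, *The chaotic analytic function*, J. Phys. A 31 (1998).

[HL] A. Harrow, R. Low, *Random quantum circuits are approximate 2-designs*, Comm. Math. Phys. 291 (2009).

[HSY] B. Hunt, T. Sauer, J. Yorke, *Prevalence*, Bull. Amer. Math. Soc. 27 (1992).

[In] M. Ingremeau, *Local weak limits of Laplace eigenfunctions*, Tunis. J. Math. 3 (2021).

[IR] M. Ingremeau, A. Rivera, *How Lagrangian states evolve into random waves*, arXiv:2011.02943.

[IV1] M. Ingremeau, M. Vogel, *Emergence of Gaussian fields in noisy quantum chaotic dynamics*, arXiv:2306.11617.

[IV2] M. Ingremeau, M. Vogel, *Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature*, arXiv:2403.13739.

[LT] M. Ledoux, M. Talagrand, *Probability in Banach Spaces*, Springer, 1991.

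[LV] P. Leboeuf, A. Voros, *Chaos-revealing multiplicative representation of quantum eigenstates*, J. Phys. A 23 (1990).

[Mo] J. Moy, *Smooth spectral statistics of random perturbations of Schrödinger operators near Anosov energy levels*, arXiv:2610.09869.

[NV] S. Nonnenmacher, A. Voros, *Chaotic eigenfunctions in phase space*, J. Stat. Phys. 92 (1998).

[Pi] G. Pisier, *Probabilistic methods in the geometry of Banach spaces*, Lecture Notes in Math. 1206 (1986).

[SR] M. Sieber, K. Richter, *Correlations between periodic orbits and their rôle in spectral statistics*, Phys. Scr. T90 (2001).

[SW] P. von Soosten, S. Warzel, *Random characteristics for Wigner matrices*, Electron. Commun. Probab. 24 (2019).

[SZ] B. Shiffman, S. Zelditch, *Distribution of zeros of random and quantum chaotic sections of positive line bundles*, Comm. Math. Phys. 200 (1999).

[Tr] J. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012).
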